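\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\zit{\mathbb{Z}}
\def\ppit{\mathbb{P}}
\def\qit{\mathbb{Q}}
\def\cit{\mathbb{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\card}{Card}
\DeclareMathOperator{\Inter}{Int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{\bf Global spectra, boundedness and a Hensley theorem for projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The volume of a lattice polytope with interior lattice points is bounded linearly by their number. We prove that this is the toric case of a theorem about all projective varieties: on a resolution of an $n$-dimensional variety of degree $d$, the number $h^0(K+H)$ is either zero or at least $d/C(n)$. When it is zero, the variety is fibred in varieties of bounded degree with the same property. As an application, we show that nondegenerate tame Landau--Ginzburg models on log Calabi--Yau varieties form a bounded family once their second spectral number at infinity is bounded from below. This is a mirror counterpart of the Borisov--Alexeev--Borisov theorem. For models of bounded index, a fixed proportion of the spectrum lies in any given interval $[0,a[$, and the global Hertling inequality follows up to a multiplicative constant.
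\end{abstract}

\section{Introduction}

Let $f$ be a convenient and nondegenerate Laurent polynomial in $n$ variables, with Newton polytope $Q$ and spectrum at infinity $\alpha_1\leq\cdots\leq\alpha_\mu$. By \cite{K} and \cite{D}, we have $\mu=n!\vol(Q)$ and, for $0<a\leq 1$, the spectral numbers smaller than $a$ correspond to the interior lattice points of $aQ$. Now Hensley \cite{Hen} and Lagarias--Ziegler \cite{LZ} show that
\begin{equation}\label{eq:Hensley}
\vol(Q)\leq C(n,a)\,\card(\Inter(aQ)\cap\zit^n).
\end{equation}
For $a=1$, this holds for every lattice polytope with an interior lattice point. In terms of $f$, inequality (\ref{eq:Hensley}) reads
\begin{equation}\label{eq:IntroSpec}
\card\{i,\ \alpha_i<a\}\geq c(n,a)\,\mu ,\qquad c(n,a)>0.
\end{equation}

This has two consequences. First, the spectrum cannot concentrate around its mean $\frac n2$. That is the qualitative content of the global Hertling conjecture studied by Douai in \cite{D}, which predicts here a variance at least $\frac{n}{12}$. Second, only finitely many polytopes satisfy $\alpha_2\geq a$, up to unimodular equivalence. The spectrum consists of the orbifold degrees of the mirror toric stack \cite{D}, and this finiteness is the theorem of A. and L. Borisov \cite{BB}. On the A-side, Birkar \cite{Bir} has extended it to all Fano varieties with log discrepancies bounded from below. The mirrors of non-toric Fano varieties are expected to be functions on log Calabi--Yau varieties, so a boundedness theorem should also hold on the B-side, where no polytope is available. Our purpose is to prove such a theorem.

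The main point is that Hensley's inequality does not need a torus. Let $X$ be a resolution of an arbitrary projective variety of dimension $n\geq 2$, let $H$ be the pull-back of the hyperplane class and let $Y\in|H|$ be general. We show in Corollary \ref{coro:sections} that
\begin{equation}\label{eq:IntroMain}
H^n\leq C(n)\,\big(p_g(Y)-h^{n-1,0}(X)\big)\leq C(n)\,h^0(X,K_X+H)
\end{equation}
as soon as $h^0(X,K_X+H)\neq0$. Otherwise, $X$ is birationally fibred in varieties $F$ of degree at most $C(n)$ with $h^0(F,K_F+H)=0$. No assumption is made on the singularities or on the canonical class. Theorem \ref{theo:main} is a more general statement, for $\qit$-divisors. The proof has three steps:
\begin{itemize}
\item we construct a fibration of $X$ whose fibres have bounded degree, and such that $H$ is very positive in all transverse directions (Proposition \ref{prop:fibration});
\item we show that an adjoint form stays square integrable near a general fibre after division by a small fixed power of any section which does not vanish on that fibre (Proposition \ref{prop:integrable}). This plays the role of Hensley's interior lattice point far from the boundary;
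\item we lift forms from the fibres, with many prescribed zeros, by the Kawamata--Viehweg vanishing theorem.
\end{itemize}
We then consider convenient and nondegenerate tame functions on log Calabi--Yau varieties (Definition \ref{def:LG}). Those with at most $k$ spectral numbers in $[0,a[$ form a bounded family (Theorem \ref{theo:bounded} and Corollary \ref{coro:BAB}). Inequality (\ref{eq:IntroSpec}) holds for them too, with a constant depending also on the Cartier index of the polar divisor (Theorem \ref{theo:spectrum}). Our constants are not explicit. In particular we do not obtain the value $\frac{n}{12}$ for the variance; notice that Hertling's local conjecture has recently been disproved \cite{BKL}.

Some cases of (\ref{eq:IntroMain}) are classical. For $n=2$, it is a form of the theorem of Castelnuovo and Hartshorne \cite{Har} on curves of large self-intersection. For toric varieties, the two alternatives correspond to (\ref{eq:Hensley}) and to the theorem of Nill and Ziegler \cite{NZ} on polytopes without interior lattice points. We know of no earlier general statement for $n\geq3$.

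The closest work is that of Ambro and Ito \cite{AI}. They define the successive minima of a line bundle, prove an analogue of Minkowski's second theorem, and suggest using the geometry of numbers to study adjoint systems (see also \cite{Bal}). We use their base loci. Lemma \ref{lemma:diff} is a form of the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}. The idea that a small Seshadri constant produces a fibration is due to Nakamaye \cite{Nak} and Hwang--Keum \cite{HK}. Fibrations by non-klt centres were used to bound degrees of Fano varieties by McKernan \cite{McK}.

Section \ref{sec:framework} fixes the notations. The three steps above are carried out in Sections \ref{sec:fibration}, \ref{sec:integrable} and \ref{sec:main}. Landau--Ginzburg models are introduced in Section \ref{sec:LG} and their boundedness is shown in Section \ref{sec:bounded}. We return to the variance in Section \ref{sec:Hertling}.

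\section{Polarized varieties and interior forms (framework)}
\label{sec:framework}

\subsection{Polarized varieties}

Varieties are irreducible and defined over $\cit$. In this text, a {\em polarized variety} $(X,H)$ is a smooth projective variety $X$ with a divisor $H$ such that $|H|$ is base point free and maps $X$ birationally onto its image. The {\em degree} of a $k$-dimensional subvariety $F$ is $H^k\cdot F$. A {\em model} of $X$ is a smooth projective variety with a birational morphism to $X$. We use the same letter for a $\qit$-Cartier divisor and for its pull-back to a model. A {\em divisor over $X$} is a prime divisor $E$ on some model $X'$. We refer to \cite{KM} for log canonical (lc) and Kawamata log terminal (klt) pairs.

We put $A_E(X):=1+\ord_EK_{X'/X}$. If $\Sigma$ is a reduced simple normal crossing (snc) divisor on $X$, then
\begin{equation}\label{eq:snc}
\ord_E\Sigma\leq A_E(X).
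\end{equation}
Let $\sigma\neq0$ be a rational form of top degree, and let $\rho$ be a generically finite dominant morphism from $X$ to a smooth variety, with ramification divisor $R$. We put
$$A_E(\sigma):=1+\ord_E\sigma=A_E(X)+\ord_E(\divi_X\sigma),\qquad A_E(\rho):=A_E(X)+\ord_ER.$$
These two numbers depend only on the valuation $\ord_E$, and not on $X$.

\subsection{Interior forms}

\begin{definition}
Let $L$ be a $\qit$-divisor on $X$. The space $I(X,L)$ of interior forms of $L$ consists of $0$ and of the rational forms $\sigma$ of top degree such that $A_E(\sigma)+\ord_EL>0$ for all divisors $E$ over $X$.
\end{definition}

This space is the same on all models, and it is $\cit$ if $X$ is a point. The condition at $E$ means $\ord_E\sigma+\lceil\ord_EL\rceil\geq0$. By (\ref{eq:snc}), we thus have
$$I(X,L)=H^0(X,K_X+\lceil L\rceil)$$
if the fractional part of $L$ has snc support.

\begin{example}\label{ex:toric}
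Let $X$ be a smooth projective toric variety and let $P$ be the invariant nef divisor of a full dimensional lattice polytope $Q$. The forms $u^m\frac{du_1}{u_1}\wedge\cdots\wedge\frac{du_n}{u_n}$, $m\in\Inter(aQ)\cap\zit^n$, are a basis of $I(X,aP)$.
\end{example}

\begin{definition}
Let $(X,H)$ be a polarized variety and let $q\geq1$ be an integer. A $\qit$-divisor $L$ is $q$-admissible if $qL$ is an integral divisor linearly equivalent to $lH$ for some integer $l\geq1$, and if the fractional part of $L$ is supported on a member of $|H|$.
\end{definition}

\noindent This property passes to models and to the general fibres of a fibration.

\section{The fibration of a polarized variety}
\label{sec:fibration}

Let $(X,H)$ be a polarized variety of dimension $n$.

\subsection{Base loci at generic points}

Choose a countable algebraically closed field $k_0\subset\cit$ over which $X$ and $H$ are defined. A point of $X(\cit)$ is {\em generic} if it lies on no proper subvariety defined over $k_0$. The group $\Aut(\cit/k_0)$ acts transitively on the generic points. If a subvariety contains a generic point, then its very general points are generic.

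Following \cite{AI}, for $t>0$ we denote by $B_t(x)$ the common zero locus of all the sections $\gamma\in H^0(X,mH)$, $m\geq1$, such that $\ord_x\gamma>mt$. This closed set contains $x$ and increases with $t$. By Noetherianity, and because we can take powers of sections, it is cut out by the sections of a single degree $m$. Its dimension at $x$ is the same for all generic $x$.

\begin{lemma}\label{lemma:diff}
Let $y\in B_t(x)$ be a generic point. Then $\ord_y\gamma\geq\ord_x\gamma-mt$ for every nonzero $\gamma\in H^0(X,mH)$. In particular $B_t(y)\subset B_{2t}(x)$.
\end{lemma}

\begin{proof}
A derivation $\partial$ of $\cit$ over $k_0$ acts on $H^0(X,mH)=H^0(X_{k_0},mH)\otimes\cit$ through the second factor. In a trivialization defined over $k_0$, it acts as a derivation of the local rings. Hence it lowers the order at any point by at most one.

Let $u_1,\dots,u_n$ be local coordinates near $y$, defined over $k_0$. The numbers $u_j(y)$ are algebraically independent over $k_0$, so there are derivations $\partial_i$ with $\partial_i(u_j(y))=\delta_{ij}$. Then $\partial_i$ sends $w_j:=u_j-u_j(y)$ to $-\delta_{ij}$, and it acts on leading forms at $y$ as $-\partial/\partial w_i$. Applying $\ord_y\gamma$ suitable derivations to $\gamma$, we get a section $\gamma'$ with $\gamma'(y)\neq0$. Because $y\in B_t(x)$, we have
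$mt\geq\ord_x\gamma'\geq\ord_x\gamma-\ord_y\gamma$.
\end{proof}

\subsection{A bound for the degree}

\begin{lemma}\label{lemma:degree}
Let $x$ be generic and let $t\geq1$ be an integer. Let $F\ni x$ be an irreducible component of both $B_t(x)$ and $B_{2t}(x)$. Then the degree $d$ of $F$ is at most $(3t)^n$.
\end{lemma}

\begin{proof}
Put $k=\dim F$ and $e=n-k$. If $e=0$, no nonzero section of $mH$ has order greater than $mt$ at $x$, so $d\leq t^n$.

Assume $e\geq1$ and let $(\mathcal O,\mathfrak m)$ be the local ring of $X$ along $F$. Take general sections $s_0,\dots,s_k$ of $H$, trivialize $H$ by $s_0$ and put $u_i=s_i/s_0$. The ring $\mathcal O$ contains the field $K=\cit(u_1,\dots,u_k)$ and its residue field has degree $d$ over $K$. Therefore
$$\dim_K\mathcal O/\mathfrak m^b=d\binom{b+e-1}{e}.$$
Choose $m$ such that the sections of $mH$ of order greater than $2mt$ at $x$ cut out $B_{2t}(x)$. They generate an $\mathfrak m$-primary ideal $\mathfrak b\subset\mathcal O$, and $\mathfrak b\subset\mathfrak m^{mt}$ by Lemma \ref{lemma:diff}.

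Since $|H|$ embeds a neighbourhood of $x$, the ring $\mathcal O$ is a localization of the algebra generated by the sections of $H$. So the finite dimensional $K$-algebra $\mathcal O/\mathfrak b$ is spanned over $K$ by the sections of $m_0H$, for some $m_0$. Multiplying by products of generators of $\mathfrak b$, we see that the sections of $(m_0+jm)H$ span $\mathcal O/\mathfrak b^j$ over $K$. They also span its quotient $\mathcal O/\mathfrak m^{jmt}$. Extract a $K$-basis of this quotient and multiply it by the monomials of degree at most $jm$ in the $u_i$'s. With $M=m_0+2jm$, this shows that the image of $H^0(X,MH)$ in $\mathcal O/\mathfrak m^{jmt}$ has complex dimension at least $d\binom{jmt+e-1}{e}\binom{jm+k}{k}$.

On the other hand, by Lemma \ref{lemma:diff}, a section of $MH$ of order greater than $Mt+jmt$ at $x$ has image zero. Thus
$$d\binom{jmt+e-1}{e}\binom{jm+k}{k}\leq\binom{Mt+jmt+n}{n}.$$
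Letting $j\to\infty$, we get $\binom{n}{k}t^ed\leq(3t)^n$.
\end{proof}

\subsection{Construction of the fibration}

\begin{proposition}\label{prop:fibration}
Let $T$ be a positive function on the positive integers. There is a number $d_0=d_0(n,T)$ with the following property. After replacing $X$ by a model, there is a surjective morphism $\pi:X\to Z$ whose general fibre is irreducible, of some dimension $k$ and of degree $d\leq d_0$, such that
$$\dim_xB_{T(d)}(x)\leq k\quad\mbox{for very general } x\in X.$$
\end{proposition}

\begin{proof}
Put $t_0=1$. Let $t_{i+1}$ be the least integer such that $t_{i+1}\geq2t_i$ and $t_{i+1}\geq T(d)$ for all $d\leq(3t_i)^n$. We take $d_0=(3t_n)^n$.

Let $x$ be generic. The numbers $\dim_xB_{t_i}(x)$ are nondecreasing and lie in $[0,n]$. So there is $i\leq n$ such that $B_{t_i}(x)$ and $B_{t_{i+1}}(x)$ have the same dimension $k$ at $x$. Put $t=t_i$ and let $F$ be a $k$-dimensional component of $B_t(x)$ through $x$. It is a component of $B_{2t}(x)$, so its degree satisfies $d\leq(3t)^n$ by Lemma \ref{lemma:degree}. Hence $T(d)\leq t_{i+1}$ and $\dim_xB_{T(d)}(x)\leq k$. It remains to see that $F$ is a fibre.

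Let $y$ be a very general point of $F$. It is generic, and it lies on no other component of $B_{2t}(x)$. By Lemma \ref{lemma:diff}, every component of $B_t(y)$ through $y$ is contained in $F$. One of them has dimension $k$, so $F$ is the only one. By conjugation, every generic point $x'$ lies on a unique component $F_{x'}$ of $B_t(x')$, and $F_y=F_{x'}$ for very general $y\in F_{x'}$.

The point $[F_x]$ of the Hilbert scheme of $X$ is fixed by $\Aut(\cit/k_0(x))$, so it is rational over $k_0(x)$. It defines over $k_0$ a rational map $\pi$ from $X$ to the Hilbert scheme, with $\pi(y)=[F_y]$ for all generic $y$. Let $Z$ be the closure of its image, and pass to a model over $k_0$ on which $\pi$ is a morphism. The fibre through $x$ contains the very general points of $F_x$. Conversely, $\pi(x)$ is generic in $Z$, so generic points of $X$ are dense in this fibre, and such a point $y$ lies on $F_y=F_x$. The fibre is therefore $F_x$.
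\end{proof}

\section{Uniform integrability of interior forms}
\label{sec:integrable}

\subsection{Varieties of bounded degree}

\begin{lemma}\label{lemma:uniform}
There is a number $\eta=\eta(n,d,q)\in\,]0,1/q]$ with the following property. Let $(F,H)$ be a polarized variety of dimension $k\leq n$ and degree $d$. Let $\lambda:F\to\ppit^k$ be given by $k+1$ sections of $H$ without common zeros, let $L$ be $q$-admissible and let $0\neq\sigma\in I(F,L)$. Then, for all divisors $E$ over $F$,
$$A_E(\sigma)+\ord_EL\geq\eta\,A_E(\lambda).$$
\end{lemma}

\begin{proof}
Let $\bar F\subset\ppit^N$ be the image of $F$ by $|H|$; we have $N\leq d+k-1$. Let $P$ be a hyperplane section whose pull-back supports the fractional part of $L$. Choose a resolution $\widetilde F\to\bar F$ and a reduced snc divisor $\Sigma$ on $\widetilde F$ such that:
\begin{itemize}
\item $\widetilde F\setminus\Sigma\to\bar F\setminus P$ is an open immersion,
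\item the ramification divisor $R$ of $\lambda:\widetilde F\to\ppit^k$ satisfies $R\leq M\Sigma$ for some integer $M\geq 0$.
\end{itemize}
The triples $(\bar F,P,\lambda)$ are parametrized by a scheme of finite type. Resolving at its generic points, spreading out and using Noetherian induction, we can choose $M$ depending only on $n$ and $d$.

Write $qL=lP+\divi g$ for a rational function $g$. The same formula defines a $\qit$-divisor $\widetilde L$ on $\widetilde F$, and $\ord_E\widetilde L=\ord_EL$ for all $E$. The coefficients of $\divi_{\widetilde F}\sigma+\widetilde L$ belong to $\frac1q\zit$ and are greater than $-1$. A prime divisor of $\widetilde F$ which is not in $\Sigma$ is also a prime divisor of $F$ which is not in $P$, so its coefficient is an integer. Hence
$$\divi_{\widetilde F}\sigma+\widetilde L\geq-(1-1/q)\Sigma.$$
By (\ref{eq:snc}) we get $A_E(\sigma)+\ord_EL\geq A_E(\widetilde F)/q$ and $A_E(\lambda)\leq(M+1)A_E(\widetilde F)$. We take $\eta=1/(q(M+1))$.
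\end{proof}

\subsection{Fibrations}

We put $\delta(n,d,q):=\eta(n,d,q)/(3d)$ and we write $F_z=\pi^{-1}(z)$.

\begin{proposition}\label{prop:integrable}
Let $(X,H)$ be a polarized variety of dimension $n$, and let $\pi:X\to Z$ be a surjective morphism whose general fibre is irreducible of degree $d$. Let $L$ be $q$-admissible with snc support. Let $\sigma\neq0$ be a section of $K_X+\lceil L\rceil$ over the preimage of a dense open subset of $Z$. Then there is a dense open set $Z^\circ\subset Z$ such that
\begin{equation}\label{eq:integrable}
A_E(\sigma)+\ord_EL>2\,\delta(n,d,q)\,\frac{\ord_E\gamma}{m}
\end{equation}
whenever $z\in Z^\circ$, the centre of $E$ meets $F_z$, and $\gamma\in H^0(X,mH)$ does not vanish identically on $F_z$.
\end{proposition}

\noindent What matters is that $Z^\circ$ does not depend on $m$ or $\gamma$.

\begin{proof}
Let $k$ be the dimension of the general fibre. Then $k+1$ general sections of $H$ have no common zero on $X^\circ=\pi^{-1}(Z^\circ)$, for some smooth dense open set $Z^\circ$. They define a morphism $\lambda:X^\circ\to\ppit^k$, and
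$$\rho=(\lambda,\pi):X^\circ\longrightarrow\ppit^k\times Z^\circ$$
is proper and generically finite of degree $d$. Let $R$ be its ramification divisor. We may pass to a model and shrink $Z^\circ$. We can thus assume that $\pi$ is smooth over $Z^\circ$, and that $\divi\sigma$, $L$ and $R$ are supported on a reduced snc divisor $\Sigma\subset X^\circ$ whose components all dominate $Z^\circ$.

Divide $\sigma$ by a local volume form of $Z^\circ$ and restrict it to a general fibre $F$. We get a nonzero element of $I(F,L|_F)$ with divisor $(\divi\sigma)|_F$. Moreover $R|_F$ is the ramification divisor of $\lambda|_F$. Lemma \ref{lemma:uniform}, applied to the components of the reduced divisor $\Sigma|_F$, gives
$$\divi\sigma+L-\eta R\geq-(1-\eta)\Sigma$$
on $X^\circ$. By (\ref{eq:snc}), it follows that
\begin{equation}\label{eq:first}
A_E(\sigma)+\ord_EL\geq\eta\,A_E(\rho)
\end{equation}
for all $E$ whose centre meets $X^\circ$.

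Let now $z$, $E$ and $\gamma$ be as in the statement. The norm $\Nm\gamma$ is a section of $\mathcal O(md)$ on $\ppit^k\times Z^\circ$. Since $\gamma$ satisfies its characteristic polynomial, it divides $\rho^*\Nm\gamma$. The zeros of $\Nm\gamma$ lie in the image of those of $\gamma$, and $F_z$ is irreducible, so $\Nm\gamma$ does not vanish identically on $\ppit^k\times\{z\}$. Its multiplicity at any point of $\ppit^k\times\{z\}$ is then at most $md$. Therefore $\frac1{md}\divi\Nm\gamma$ is lc near $\ppit^k\times\{z\}$. Pulling back by $\rho$, see \cite[Proposition 5.20]{KM}, we get
\begin{equation}\label{eq:second}
\ord_E\gamma\leq\ord_E\rho^*\Nm\gamma\leq md\,A_E(\rho).
\end{equation}
Because $A_E(\rho)>0$, inequalities (\ref{eq:first}) and (\ref{eq:second}) give (\ref{eq:integrable}).
\end{proof}

\section{A Hensley theorem for projective varieties}
\label{sec:main}

\subsection{The inequality}

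\begin{theorem}\label{theo:main}
Let $n\geq2$ and $q\geq1$. There is a constant $C=C(n,q)$ with the following property. Every polarized variety $(X,H)$ of dimension $n$ has a model with a surjective morphism $\pi:X\to Z$, whose general fibre $F$ is irreducible of degree at most $C$, such that for every $q$-admissible divisor $L$:
\begin{enumerate}
\item if $I(F,L|_F)=0$, then $I(X,L)=0$;
\item if $I(F,L|_F)\neq0$, then $H^n\leq C\,\big(\dim I(X,L)-\dim I(X,L-H)\big)$.
\end{enumerate}
In particular, either $I(X,L)=0$ or $H^n\leq C\dim I(X,L)$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:fibration} with the function $T(d)=n/\delta(n,d,q)$. Let $k$ and $d\leq d_0$ be the dimension and the degree of $F$. We write $\delta=\delta(n,d,q)$ and $T=T(d)$, so that $\delta T=n$.

Passing to a model, we may assume that $L$ has snc support. By adjunction and generic base change, the torsion free sheaf $\pi_*\mathcal O(K_X+\lceil L\rceil)$ has rank $\dim I(F,L|_F)$. This gives the first assertion.

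Assume that this rank is positive and put $h=\dim I(X,L)-\dim I(X,L-H)$. Let $Y$ be a very general member of $|H|$. It is smooth and irreducible, and $h$ is the dimension of the restriction of $H^0(X,K_X+\lceil L\rceil)$ to $Y$. If $k=n$, then $h\geq1$ and $H^n\leq d_0$, and we are done. For $k<n$ we will show that
$$H^n\leq h\,(T+1)^n,$$
which is enough because $d\leq d_0$. Assume the contrary.

\smallskip
{\em Choice of the points.} Take a form $\sigma$ and an open set $Z^\circ$ as in Proposition \ref{prop:integrable}, with $\pi$ smooth over $Z^\circ$. Let $X^*$ be the complement in $\pi^{-1}(Z^\circ)$ of the supports of $L$ and $\divi\sigma$. Choose $x_1,\dots,x_h\in Y\cap X^*$ such that every element of $I(X,L)$ vanishing at these points vanishes on $Y$.

There is an effective $\qit$-divisor $\Gamma\sim_{\qit}H$ which does not contain $Y$ and has multiplicity at least $T$ at each $x_j$. This is clear if $h=0$. Otherwise, a dimension count gives an effective $\Gamma_0\sim_{\qit}H$ with multiplicity at least $T+1$ at each $x_j$. Write $\Gamma_0=cY+\Gamma_1$, where $\Gamma_1$ does not contain $Y$. Then $c\leq1$ and $\Gamma_1$ has multiplicity at least $T$ at each $x_j$. Hence $c<1$, and we take $\Gamma=\Gamma_1/(1-c)$.

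Let $x$ be a very general point of $Y$ and put $z=\pi(x)$. We have $x\in X^*$, $x\notin\Gamma$ and $\dim_xB_T(x)\leq k$. The set of the $z'\in Z^\circ$ such that $F_{z'}\subset B_T(x)$ is closed. It contains no curve through $z$, because the preimage of such a curve has dimension $k+1$ at $x$. So $z$ has a Zariski open neighbourhood $Z'\subset Z^\circ$ such that $\Gamma$ contains no fibre over $Z'$, and $B_T(x)$ contains no fibre over $Z'\setminus\{z\}$.

Notice that $x_j\notin F_z$. Otherwise (\ref{eq:integrable}), applied to $\Gamma$ and to the blow-up of $x_j$, would give $n>2\delta T=2n$.

\smallskip
{\em Vanishing.} Choose $m$ such that $V=\{\gamma\in H^0(X,mH),\ \ord_x\gamma>mT\}$ cuts out $B_T(x)$. We have $V\neq0$ because $k<n$. Let $X'$ be a model, dominating the blow-up of $x,x_1,\dots,x_h$, on which the moving part of $|V|$ is free. Let $m\Phi$ be the fixed part. We may assume that the union of the supports of $L$, $\Gamma$ and $\Phi$ is snc. Put $\Delta=\delta(\Phi+\Gamma)$. If $qL\sim lH$, then
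$$L-\Delta\equiv(l/q-2\delta)H+\delta(H-\Phi)$$
is nef and big, because $2\delta<1/q$. Consider the sheaves
$$\mathcal G=\mathcal O(K_{X'}+\lceil L-\Delta\rceil)\subset\mathcal F=\mathcal O(K_{X'}+\lceil L\rceil).$$
By the Kawamata--Viehweg theorem, $H^1(X',\mathcal G)=0$. So the map $I(X,L)\to H^0(X',\mathcal F/\mathcal G)$ is surjective.

\smallskip
{\em Lifting.} Let $E\subset X'$ be a prime divisor which meets the fibre over some $z'\in Z'\setminus\{z\}$. There is $\gamma\in V$ which does not vanish identically on $F_{z'}$, and $\ord_E\Phi\leq\ord_E\gamma/m$. Applying (\ref{eq:integrable}) to $\gamma$ and to $\Gamma$, we get
$$A_E(\sigma)+\ord_E(L-\Delta)>0.$$
Thus $\sigma$, which is a section of $\mathcal F$ over $Z'$, is a section of $\mathcal G$ over $Z'\setminus\{z\}$. Its class in $\mathcal F/\mathcal G$ is supported on the fibre over $z$ and extends by zero to $X'$. Let $\tau\in I(X,L)$ be a lift of this class. Then $\tau$ is a section of $\mathcal G$ over $Z\setminus\{z\}$, and $\tau-\sigma$ is a section of $\mathcal G$ over $Z'$.

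Let $y$ be one of the points $x,x_1,\dots,x_h$, and let $E_y$ be the exceptional divisor of its blow-up. We have $\ord_{E_y}L=0$ and $\ord_{E_y}\Delta\geq\delta T=n$, while a local volume form at $y$ has order $n-1$ along $E_y$. So a form which is regular at $y$ and lies in $\mathcal G$ along $E_y$ vanishes at $y$. We conclude that $\tau(x_j)=0$ for all $j$ and that $\tau(x)=\sigma(x)\neq0$. Since $x\in Y$, this contradicts the choice of the $x_j$'s.
\end{proof}

\subsection{Hyperplane sections and examples}

\begin{corollary}\label{coro:sections}
Let $X$ be a resolution of a projective variety of dimension $n\geq2$, let $H$ be the pull-back of the hyperplane class and let $Y\in|H|$ be general. Put $C=C(n,1)$. Exactly one of the following holds:
\begin{enumerate}
\item $H^n\leq C\,(p_g(Y)-h^{n-1,0}(X))\leq C\,h^0(X,K_X+H)$;
\item $h^0(X,K_X+H)=0$, and a model of $X$ has a fibration (possibly over a point) whose general fibre $F$ has positive dimension, has degree at most $C$ and satisfies $h^0(F,K_F+H)=0$.
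\end{enumerate}
\end{corollary}

\begin{proof}
Take $L=H$ in Theorem \ref{theo:main}. Because $H^1(X,K_X+H)=0$, the residue sequence gives $h^0(K_X+H)-h^0(K_X)=p_g(Y)-h^1(K_X)$, and $h^1(K_X)=h^{n-1,0}(X)$.
\end{proof}

For instance, the rationally connected projective varieties of dimension $n$ whose hyperplane sections are birational to Calabi--Yau manifolds have bounded degree, whatever their singularities. For $n=2$ this is del Pezzo's bound. The second alternative contains the scrolls. The Veronese embeddings show that the linear order of growth is the best possible.

\begin{example}
We test Theorem \ref{theo:main} on two known cases.
\begin{enumerate}
\item In the situation of Example \ref{ex:toric}, take $H=nP$ and $L=P$. We get inequality (\ref{eq:Hensley}) for $a=1$.
\item Let $X$ be a Fano manifold. By \cite{Kol}, $H=-qK_X$ is very ample for some $q=q(n)$. For $L=-K_X$ we have $\dim I(X,L)=1$, and we get the bound for $(-K_X)^n$ of Koll\'ar, Miyaoka and Mori \cite{KMM}.
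\end{enumerate}
\end{example}

\section{Landau--Ginzburg models and their spectrum}
\label{sec:LG}

\subsection{Log Calabi--Yau models}

From now on $n\geq 2$, and $X$ may be singular.

\begin{definition}\label{def:LG}
A nondegenerate log Calabi--Yau model $(U,f)$ is a regular function $f$ on a smooth $n$-dimensional variety $U$, together with a normal projective compactification $X$ with reduced boundary divisor $D=X\setminus U$, such that:
\begin{enumerate}
\item $(X,D)$ is lc and there is a rational $n$-form $\Omega$ with $\divi\Omega=-D$;
\item (convenience) the polar divisor $P=\sum m_jD_j$ of $f$ is $\qit$-Cartier and ample, with support $D$;
\item (nondegeneracy) $(X,D+Y)$ is lc, where $Y$ is the closure of a general fibre of $f$.
\end{enumerate}
Its index is the least positive integer $r$ such that $rP$ is Cartier. It is tame if $f$ is cohomologically tame in the sense of \cite{Sab}.
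\end{definition}

A convenient and nondegenerate Laurent polynomial gives a tame model of index one, $X$ being the toric variety of its Newton polytope. More generally, let $(X,D)$ satisfy the first condition, with $U$ smooth, and let $P$ be an effective, ample and base point free Cartier divisor with support $D$. By Bertini's theorem, a general $f\in H^0(X,P)$ gives a model of index one.

The number $A_E(\Omega)$ is the log discrepancy of $E$ for $(X,D)$, and it is positive if the centre of $E$ meets $U$. The definition thus gives, for all divisors $E$ over $X$,
\begin{equation}\label{eq:lc}
A_E(\Omega)\geq\ord_EY\geq0\qquad\mbox{and}\qquad A_E(\Omega)+\ord_EP>0.
\end{equation}
For $a>0$, the substitute for the number of interior lattice points of $aQ$ is
$$\ell_f(a):=h^0(X,\lceil aP\rceil-D)=\dim\{g\in\mathcal O(U),\ \ord_{D_j}g>-am_j\ \mbox{for all } j\}\geq1.$$

\subsection{The small spectral numbers}

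If $f$ is tame, its spectrum at infinity $\alpha_1\leq\cdots\leq\alpha_\mu$ is contained in $[0,n]$ and is symmetric about $\frac n2$. Here $\mu$ is the number of critical points, counted with multiplicities \cite{Sab}.

\begin{proposition}\label{prop:small}
Let $(U,f)$ be a tame nondegenerate log Calabi--Yau model and let $0<a\leq1$. Then $\card\{i,\ \alpha_i<a\}=\ell_f(a)$.
\end{proposition}

\begin{proof}
Let $X'\to X$ be a resolution which is an isomorphism over $U$, such that $D'=X'\setminus U$ is snc and $f$ extends to a morphism $X'\to\ppit^1$. Let $P'$ be its polar divisor on $X'$. By \cite[\S8.e]{SY}, the spectrum at infinity is the sequence of jumps of the irregular Hodge filtration $F^\bullet$ of $H^n(U,d+df)$. For $0\leq b<1$, the complex which defines $F^{n-b}$ has the single term $\Omega^n_{X'}(\log D')(\lfloor bP'\rfloor)$, and its hypercohomology injects into $H^n(U,d+df)$ by the main theorem of \cite{ESY}. Using the symmetry, we get
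$$\card\{i,\ \alpha_i\leq b\}=h^0(X',K_{X'}+D'+\lfloor bP'\rfloor).$$

For a component $E$ of $D'$ we have $\ord_EP'=\ord_EP-\ord_EY$, because $\divi(f-c)=Y-P$ with $c$ general. So the sections on the right are the forms $g\Omega$, $g\in\mathcal O(U)$, such that
$$(\ord_Eg+b\ord_EP)+(A_E(\Omega)-b\ord_EY)\geq0$$
for all these $E$. For $E=D_j$ the second bracket vanishes, which forces $\divi g+bP\geq0$ on $X$. Conversely, this condition makes the first bracket non-negative for all $E$, and the second one is non-negative by (\ref{eq:lc}). The dimension is therefore $h^0(X,\lfloor bP\rfloor)$. We conclude by taking $b<a$ close to $a$.
\end{proof}

\section{Boundedness of Landau--Ginzburg models}
\label{sec:bounded}

We will use the following results. In both, the dimension is fixed and the coefficients belong to a fixed set of rational numbers satisfying the descending chain condition.
\begin{itemize}
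\item[(A)] There are $m$ and $v_0>0$ such that, for every projective lc pair $(X,B)$ with $K_X+B$ big, the system $|\lfloor m(K_X+B)\rfloor|$ is birational and $\vol(K_X+B)\geq v_0$ \cite[Theorem 1.3]{HMX}.
\item[(B)] The projective klt pairs $(X,B)$ with $B$ big and $K_X+B\sim_{\qit}0$ form a bounded family \cite[Theorem 1.3]{HX}.
\end{itemize}
In this section, nothing is assumed about the index.

\subsection{The volume of the polar divisor}

\begin{proposition}\label{prop:volume}
For $a>0$ there is a constant $C_1(n,a)$ such that $P^n\leq C_1(n,a)\,\ell_f(a)$ for every nondegenerate log Calabi--Yau model of dimension $n$.
\end{proposition}

\begin{proof}
Since $\ell_f$ is nondecreasing, we may assume that $a=1/s$ for an integer $s$. We have $P\sim K_X+D+Y$, so (A) gives $m=m(n)$ such that $|mP|$ is birational. For $p\geq m$, take a resolution $X'\to X$ on which the moving part of $|pP|$ is free. Let $P_p$ be the member of this moving part defined by the function $1$. It is the supremum of the polar divisors on $X'$ of the elements of $H^0(X,pP)$. Then $(X',P_p)$ is a polarized variety, and
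$$p\,(f)_\infty\leq P_p\leq pP.$$

Put $p=1+nm$ and $L=\frac1{sp}P_p$. This divisor is $sp$-admissible. If $A_E(\Omega)=0$, then $\ord_EY=0$ and $\ord_EP>0$ by (\ref{eq:lc}), so $f$ has a pole along $E$ and $\ord_EL>0$. Hence $\Omega\in I(X',L)$. Looking at the prime divisors of $X$, we also see that $I(X',L)\subset H^0(X,\lceil aP\rceil-D)\,\Omega$. Theorem \ref{theo:main} gives $P_p^n\leq C(n,sp)\,\ell_f(a)$. A variety of dimension $n$ and degree $d$ spans a projective space of dimension at most $d+n-1$, so
$$h:=h^0(X,pP)\leq P_p^n+n\leq(C(n,sp)+n)\,\ell_f(a).$$

It remains to show that $P^n\leq h\,(n+1)^n$. If not, there is an effective $\Gamma\sim_{\qit}\frac n{n+1}P$ with multiplicity at least $n$ at $h$ general points of $U$. Take a log resolution $X'$ which dominates the blow-up of these points and on which $P_m$ is free. By the Kawamata--Viehweg theorem,
$$h^0(X',K_{X'}+\lceil P-\Gamma\rceil+jP_m)$$
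is a polynomial of degree $n$ in $j\geq0$. So it is nonzero for some $j\leq n$. A nonzero section has the form $g\Omega$, where $g\in H^0(X,(1+jm)P)\subset H^0(X,pP)$ vanishes at the $h$ general points. This is impossible in a space of dimension $h$.
\end{proof}

\subsection{A mirror Borisov--Alexeev--Borisov theorem}

\begin{theorem}\label{theo:bounded}
Fix $n$, $k$ and $a>0$. The nondegenerate log Calabi--Yau models $(U,f)$ of dimension $n$ with $\ell_f(a)\leq k$ form a bounded family: they all occur as fibres of finitely many algebraic families over bases of finite type.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:volume}, $P^n=\sum_jm_j\,P^{n-1}\cdot D_j$ is bounded. By adjunction, the restriction of $P\sim K_X+D+Y$ to the normalization of $D_j$ is the log canonical class of an lc pair with coefficients in $\{1-\frac1i,\ i\geq1\}\cup\{1\}$. So (A) gives a uniform positive lower bound for $P^{n-1}\cdot D_j$. Hence there is an integer $M\geq2$, depending only on $n$, $k$ and $a$, such that $m_j<M$ for all $j$.

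Put $B=D+\frac1M(Y-P)$. This divisor is effective, with coefficients in $\frac1M\zit$ and support $D\cup Y$. It is big because $B\geq\frac1MY$, and $K_X+B\sim_{\qit}0$. By (\ref{eq:lc}), its log discrepancies satisfy
$$A_E(\Omega)-\frac{\ord_EY}{M}+\frac{\ord_EP}{M}\geq\Big(1-\frac1M\Big)A_E(\Omega)+\frac{\ord_EP}{M}>0.$$
So $(X,B)$ is klt, and it belongs to a bounded family by (B). Given $(X,B)$, the choice of the component $Y$ determines $D$ and $P$. Last, the divisor $Y-P$ determines $f$ up to $f\mapsto c_1f+c_2$.
\end{proof}

\begin{corollary}\label{coro:BAB}
Fix $n$, $k$ and $0<a\leq1$. The tame nondegenerate log Calabi--Yau models of dimension $n$ with at most $k$ spectral numbers in $[0,a[$ form a bounded family, and they have finitely many spectra. In particular, $\alpha_2\to0$ along any sequence of tame nondegenerate log Calabi--Yau models of dimension $n$ with $\mu\to\infty$.
\end{corollary}

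\begin{proof}
Boundedness follows from Proposition \ref{prop:small} and Theorem \ref{theo:bounded}, and $\mu$ is bounded in a bounded family. The $\alpha_i$'s lie in $[0,n]$, and the numbers $\exp(2\pi\sqrt{-1}\,\alpha_i)$ are roots of unity which are eigenvalues of a rational matrix of size $\mu$. This leaves finitely many possibilities.
\end{proof}

If $f$ is a Laurent polynomial whose Newton polytope has primitive vertices, the condition $\alpha_2\geq a$ says that the mirror toric Fano variety has log discrepancies at least $a$. The case $k=1$ of the corollary is then the theorem of \cite{BB}.

\section{Hertling's inequality up to a constant}
\label{sec:Hertling}

\begin{theorem}\label{theo:spectrum}
Fix $n\geq2$, $r\geq1$ and $0<a\leq1$. There is a constant $c(n,r,a)>0$ such that
$$\card\{i,\ \alpha_i<a\}\geq c(n,r,a)\,\mu$$
for every tame nondegenerate log Calabi--Yau model of dimension $n$ and index $r$.
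\end{theorem}

\begin{proof}
By (\ref{eq:lc}), the pair $(X,D-\varepsilon P)$ is klt for small $\varepsilon>0$, and $rP-(K_X+D-\varepsilon P)$ is ample. By Koll\'ar's effective base point freeness and very ampleness \cite[Theorem 1.1 and Lemma 1.2]{Kol}, $mP$ is very ample for some $m=m(n,r)$. The differentials of the elements of $H^0(X,mP)$ then generate $\Omega^1_U$. So the Jacobian ideal of $f$ is generated by the functions
$$\frac{df\wedge dg_1\wedge\cdots\wedge dg_{n-1}}{\Omega},\qquad g_i\in H^0(X,mP).$$
At the generic point of $D_j$, the differential of a function with a pole of order $e$ is a logarithmic form times a function with a pole of order $e$, and $\Omega$ generates the logarithmic $n$-forms. These functions therefore belong to $H^0(X,nmP)$. Take $n$ general linear combinations of them. Each critical point of $f$ is an isolated common zero, with multiplicity at least its Milnor number. B\'ezout's inequality gives $\mu\leq(nm)^nP^n$, and we conclude by Propositions \ref{prop:volume} and \ref{prop:small}.
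\end{proof}

\begin{corollary}
For the same models,
$$\frac1\mu\sum_{i=1}^{\mu}\Big(\alpha_i-\frac n2\Big)^2\geq\frac{(n-1)^2}{2}\,c(n,r,1/2)>0.$$
\end{corollary}

\begin{proof}
Use the spectral numbers in $[0,\frac12[$ and their symmetric ones in $]n-\frac12,n]$.
\end{proof}

Here $\alpha_1=0$ and $\alpha_\mu=n$, so this is the inequality conjectured in \cite{D}, with $\frac1{12}$ replaced by a positive constant depending only on $n$ and $r$.

Our arguments leave two questions open. Does Corollary \ref{coro:BAB} hold for all tame functions on affine log Calabi--Yau varieties, without the nondegeneracy condition? And does $H^n\leq C(n)\,h^0(K_X+H)$ hold for every nef and big divisor $H$ on a projective manifold, when the right hand side is nonzero? For the second one, the main obstacle is Lemma \ref{lemma:uniform}: a bound for the volume no longer bounds the fibres.

\end{document}
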